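\documentstyle[12pt,amssymb]{article}
\begin{document}
\title{On rational self-maps of minimal degree growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\def\D{{\cal D}}\def\S{{\cal S}}\def\G{{\cal G}}\def\U{{\cal U}}\def\V{{\cal V}}
\def\ord{{\rm ord}}\def\vol{{\rm vol}}\def\Q{{\bf Q}}

\begin{abstract}
Let $f$ be a dominant rational self-map of a $d$-dimensional variety, of topological degree $q^d>1$, whose iterates have degrees $O(q^n)$. We prove that $f$ is birationally conjugate to an endomorphism with a polarized iterate, unless it has a totally invariant valuation which is recurrent but not periodic. The exception never occurs on non-uniruled varieties, where $f$ comes from an abelian variety, nor on ${\bf P}^1$-bundles over them.
\end{abstract}

A projective variety rarely has an endomorphism of degree greater than one. Amerik \cite{A} showed, for instance, that a projective bundle has one over its base only when it becomes trivial on a finite cover (see also \cite{AK}). Much is now known about {\it polarized} endomorphisms, those with $h^*P\sim mP$ for some ample $P$ and some $m>1$ (\cite{NZ}, \cite{MZ}, \cite{Y}). Rational self-maps are far more common: every unirational variety has plenty of them. This suggests the following question.

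\medskip
{\it Let $f$ be a dominant rational self-map of a smooth complex projective variety $X$. When is $f$ birationally conjugate to a polarized endomorphism?}
\medskip

There is an obvious necessary condition. Let $d=\dim X$, let $H$ be very ample, and write $\delta=q^d$ for the topological degree of $f$. The degrees $(f^{n*}H\cdot H^{d-1})$ are always at least $q^nH^d$. We say that $f$ has {\it minimal growth} if they are $O(q^n)$. This is a birational property, and polarized endomorphisms have it. For $\delta=1$ it means that the degrees are bounded, and Weil's theorem \cite{W} then turns $f$ into an automorphism.

For $\delta>1$ there is one more obstruction. The map $(x,y)\mapsto(x^3y^{-4},x^4y^3)$ has minimal growth with $q=5$, but it does not even have an algebraically stable model \cite{F}. The reason is that it turns the circle of monomial valuations through an irrational angle. We prove that, in every dimension, behaviour of this kind is the only thing that can go wrong.

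Write $f_*v=v\circ f^*$ for a valuation $v$. Call $v$ {\it totally invariant} if every valuation in its grand orbit has exactly one preimage under $f_*$.

\medskip
{\bf Theorem 1} {\it Suppose that $f$ has minimal growth and $\delta>1$. Then at least one of the following holds.

(a) $f$ is birationally conjugate to an endomorphism of a normal projective variety which has a polarized iterate.

(b) There is a totally invariant quasi-monomial valuation $v$ such that the valuations $q^{-n}f^n_*v$, $n\geq0$, are pairwise non-proportional and accumulate at $v$.}
\medskip

For two classes of varieties, the growth condition alone is decisive.

\medskip
{\bf Theorem 2} {\it Suppose that $f$ has minimal growth and $\delta>1$.

1) If $X$ is not uniruled, then (a) holds. Moreover, $f$ is birationally conjugate to the map induced by an endomorphism of an abelian variety on a quotient by a finite group acting freely in codimension one.

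2) If $X$ is birational to a ${\bf P}^1$-bundle, or a conic bundle, over a non-uniruled variety, then (a) holds.}
\medskip

The closest earlier result I know is due to Favre and Jonsson \cite{FJ}: a polynomial map of ${\bf C}^2$ of minimal growth extends to an endomorphism of a toric surface. When $f$ is already a morphism, criteria for being polarized are given in \cite{NZ} and \cite{MZ}, and our last step follows those papers. The use of an invariant class on all birational models at once comes from \cite{BFJ} and \cite{DF}. Section 2 adapts to rational maps the averaged ramification studied by Yoshikawa \cite{Y} for endomorphisms, and the perturbation of weights in Lemma 3.2 also appears there.

We use one recent preprint, the proof of the Jonsson--Musta\c t\u a conjecture in \cite{Z}. It enters only in Lemma 2.2, and part 1) of Theorem 2 does not depend on it.

I have not classified the maps in case (b), and I do not claim that (a) and (b) exclude each other. Case (b) is not confined to monomial maps: it also contains $(x^3y^{-4},\,x^4y^3,\,z^5+x)$.

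Both theorems pass from a countable algebraically closed field of definition $k$ to ${\bf C}$, since a quasi-monomial valuation extends with the same weights. So we work over $k$. The case of curves is trivial, and we assume $d\geq2$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\bigskip
{\bf 1. Proof of Theorem 1: an invariant set of divisors}
\medskip

Let $\V$ be the set of non-trivial real valuations of $k(X)/k$ with finite log discrepancy $A(v)$, with the topology of pointwise convergence. Put $\deg D=D\cdot H^{d-1}$. We use the following facts from \cite{JM}. The function $A$ is homogeneous and lower semicontinuous. For an effective divisor $D$ on $X$, with multiplier ideal $J(D)$,
$$v(D)\leq \deg(D)A(v),\qquad v(D)-A(v)\leq v(J(D))\leq v(D).$$
In particular the sets $\{A\leq R\}\cup\{0\}$ are compact and metrizable.

We identify a prime divisor $E$ over $X$ with $\ord_E$, and call it {\it exceptional} if it is not a divisor on $X$. Its image $f(E)$ is defined by $f_*\ord_E=e\cdot\ord_{f(E)}$, where $e$ is the ramification index. The residue degree is denoted by $r$.

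A {\it Cartier $b$-divisor} $M$ is a $\Q$-divisor on some smooth projective model of $X$, taken up to pull-back. We regard it as the continuous function $M(v)=v(M)$ on $\V$. Its {\it trace} $M_X$ is its push-forward to $X$, and $\deg M=\deg M_X$. If $M$ is ample on its model, then $(M_X-M)(v)$ is the infimum of $v(M'_X)$ over all effective $M'\sim_\Q M$. Hence, for every nef $M$,
$$0\leq M_X-M\leq\deg(M)\,A.\eqno(1)$$

For a function $\psi$ on $\V$ put
$$\Lambda\psi(w)=\delta^{-1}\sum_{f_*v=w}n_v\,\psi(v).$$
Here $n_v$ is the product of the ramification index and the residue degree, so that $\sum n_v=\delta$. If $M$ is a Cartier $b$-divisor, then $\delta\Lambda M$ is its norm. Thus $\Lambda M$ is Cartier, and it is nef or semiample when $M$ is.

An inequality between numerical classes means that the difference is pseudo-effective. Siu's inequality \cite[2.2.15]{L} says that $\vol(P-Q)\geq P^d-dP^{d-1}Q$ for nef $P$ and $Q$. Apply it to $H$ and $H_n=q^{-n}f^{n*}H$, which have the same volume. Minimal growth gives first $H_n\leq CH$, and then $H\leq CH_n$. By the projection formula it follows that, for every nef $M$,
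$$\deg f^{n*}M\leq Cq^n\deg M,\qquad\deg\Lambda^nM\leq Cq^{-n}\deg M.\eqno(2)$$

\medskip
{\bf Lemma 1.1} {\it Let $D_i$ be effective $\Q$-divisors on $X$ of bounded degree. After passing to a subsequence, their classes converge to some $\alpha$, and $b(v)=\lim v(D_i)$ exists for all $v\in\V$. For each $m\geq1$ there are an ideal $I_m$ and a line bundle $L_m$ such that $L_m-m\alpha$ is bounded, $I_m\otimes L_m$ is globally generated, and
$$v(I_m)\leq mb(v)\leq v(I_m)+A(v).$$}

{\it Proof:} Arrange that the classes converge. Choose $L_m$ with $L_m-m\alpha$ bounded and $L_m-m\alpha-K_X-(d+1)H$ ample. By Nadel vanishing, for large $i$ the sheaf $J(mD_i)\otimes L_m$ is generated by its space of sections $V_i\subset H^0(L_m)$.

Let $V$ be a minimal subspace containing infinitely many $V_i$, and discard the other $V_i$. Let $I_m$ be the base ideal of $V$. Given $v$, the sections of $V$ of value greater than $v(I_m)$ form a proper subspace. So $v(J(mD_i))=v(I_m)$ for large $i$. A diagonal extraction in $m$ finishes the proof.
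\medskip

A {\it nef $b$-class} is a limit, trace by trace on all models, of classes of nef Cartier $b$-divisors. Dang and Favre \cite{DF} proved that it is the limit of a decreasing sequence of nef Cartier classes. They also proved that the limits of intersection products along such sequences do not depend on the sequences.

Let $\theta$ be a limit of a subsequence of the Ces\`aro means of the $H_n$. Then $f^*\theta=q\theta$ and $cH\leq\theta\leq CH$. Choose nef Cartier classes $\Theta_j$ decreasing to $\theta$, and put
$$\gamma(M)=\lim_j\ \Theta_j^{d-1}\cdot M.$$
The classes $q^{-1}f^*\Theta_j$ also decrease to $\theta$. Therefore
$$\gamma(\Lambda M)=q^{-1}\gamma(M),\qquad\gamma(M)\geq c\deg M\ \mbox{ for nef }M.\eqno(3)$$

\medskip
{\bf Lemma 1.2} {\it For every smooth model $W$ we have $\gamma(K_W)\leq0$.}

\medskip
{\it Proof:} Fix $i$, a smooth model $X'$ carrying $\Theta_i$, and an ample class $H'$ on $X'$. Fix $n$ and $\epsilon,\eta>0$. For large $j$, the trace of $q^{-n}f^{n*}\Theta_j$ on $X'$ is at most $\Theta_i+\eta H'$. The trace of $f^{n*}K_W$ is at most $K_{X'}$, by the Hurwitz formula.

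The operator $q^{-n}f^{n*}$ preserves volumes, and taking traces does not decrease them. So
$$\vol(\Theta_j+\epsilon K_W)\leq\vol(\Theta_i+\eta H'+\epsilon q^{-n}K_{X'}).$$
By Siu's inequality the left side is at least $\Theta_j^d+d\epsilon\,\Theta_j^{d-1}K_W-C\epsilon^2$, with $C$ independent of $j$. Let successively $j\to\infty$, $\eta\to0$, $n\to\infty$ and $i\to\infty$. We get $d\epsilon\gamma(K_W)\leq C\epsilon^2$ for all small $\epsilon$, which proves the lemma.

\medskip
{\bf Lemma 1.3} {\it There is a Borel measure $\nu$ on $\{A=1\}$ such that $\gamma(M)=\int M\,d\nu$ for all Cartier $b$-divisors $M$. It has the following properties.

1) $\int\Lambda\psi\,d\nu=q^{-1}\int\psi\,d\nu$ for every homogeneous Borel function $\psi\geq0$.

2) The set $\V'$ of valuations whose centre on $X$ has codimension at least two satisfies $\int_{\V'}A\,d\nu<\infty$.}

\medskip
{\it Proof:} The Cartier $b$-divisors form a lattice of functions, and $\gamma$ is a positive linear form on it. We apply the Daniell--Stone theorem to the quotients $M/D$, where $D$ runs through the effective divisors on $X$. What has to be checked is that $\gamma(M_j)\to0$ whenever $M_j$ decreases pointwise to $0$.

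Take an effective integral divisor $D\geq M_1$ on $X$, and let $R>1$. By Dini's theorem, $M_j\leq D/R$ on the compact set $\{D=1,\ A\leq R\}$ for large $j$. On the rest of $\{D=1\}$ we have $M_j\leq A/R$. So $N=\max(M_j-D/R,0)$ is at most $A/R$, and it vanishes wherever $D$ does.

Let $W\to X$ be a smooth model carrying $N$. Since $A(E)\leq2(A(E)-1)$ for exceptional $E$, we get $RN\leq2K_{W/X}+D$. By Lemma 1.2, $\gamma(K_{W/X})\leq-\gamma(K_X)$. Hence $\gamma(M_j)\leq C/R$, as required.

Property 1) holds for Cartier $b$-divisors by (3), and therefore in general.

For 2), recall that $A(v)$ is the supremum of the values of $A$ on the monomial retractions of $v$. Let $v\in\V'$. After toric blow-ups, a retraction of $v$ on a high enough model is monomial in exceptional divisors only. Thus $A(v)\leq2\sup_WK_{W/X}(v)$, and monotone convergence gives $\int_{\V'}A\,d\nu\leq-2\gamma(K_X)$.
\medskip

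Let $\nu(E)$ be the integral of the function which equals $t$ at $t\cdot\ord_E$ and $0$ elsewhere. Property 1) gives
$$\nu(E)=r\,q^{-(d-1)}\,\nu(f(E)).\eqno(4)$$
So $\nu$ is either positive on a whole grand orbit of divisors or zero on all of it.

\medskip
{\bf Lemma 1.4} {\it There is $c>0$ such that $\nu(E)\geq c\deg E$ for all but finitely many prime divisors $E\subset X$.}

\medskip
{\it Proof:} Otherwise there are distinct $E_i$ with $\nu(E_i)/\deg E_i\to0$. Apply Lemma 1.1 to $D_i=E_i/\deg E_i$. We have
$$\gamma(D_i)=\nu(E_i)/\deg E_i+\int_{\V'}D_i\,d\nu.$$
Since $D_i\leq A$, dominated convergence gives $\gamma(\alpha)=\int_{\V'}b\,d\nu$.

The function $b$ vanishes on the divisors of $X$, because the $E_i$ are distinct. Hence so does $v\mapsto v(I_m)$. Let $M_m$ be the moving part of $I_m\otimes L_m$, divided by $m$. It is nef, of degree $1+O(1/m)$, and
$$\gamma(M_m)=\gamma(\alpha)-\int_{\V'}b\,d\nu+O(1/m)=O(1/m).$$
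This contradicts (3).

\medskip
{\bf Proposition 1.5} {\it After replacing $X$ by a higher smooth model, all but finitely many prime divisors of $X$ have their whole grand orbit among the divisors of $X$.}

\medskip
{\it Proof:} We first show that an infinite grand orbit on which $\nu>0$ has only finitely many exceptional members. By Lemma 1.3,
$$\sum_{E\ {\rm exceptional}}A(E)\nu(E)<\infty.\eqno(5)$$
Let $\nu(E)>0$, and let $D$ be a very ample divisor containing the centre of $E$. In the next two estimates, $e$ and $r$ refer to $f^n$, and $c$ depends on $E$ but not on $n$.

The divisor $\Lambda^nD$ has order at least $r\delta^{-n}$ along $f^n(E)$. By (1) and (2), this order is at most $Cq^{-n}A(f^n(E))$. Together with (4) this gives
$$A(f^n(E))\,\nu(f^n(E))\geq c.\eqno(6)$$
Similarly, if $f^n(E')=E$, then $f^{n*}D$ has order at least $e$ along $E'$, so $A(E')\geq ceq^{-n}$. Since $\sum er=\delta^n$, we get
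$$\sum_{f^n(E')=E}A(E')\,\nu(E')\geq c.\eqno(7)$$

Let ${\cal T}$ be the finite set of divisors of $X$ with exceptional image. Suppose that an exceptional member $E$ of our grand orbit is not in the forward orbit of ${\cal T}$. Then all iterated preimages of $E$ are exceptional. The grand orbit is infinite, so after replacing $E$ by one of these preimages we may assume that $E$ is not periodic. The sets $f^{-n}(E)$ are then disjoint, and (7) contradicts (5).

So every exceptional member lies in the forward orbit of ${\cal T}$. By (5) and (6), that forward orbit contains only finitely many exceptional divisors with $\nu>0$. This proves the claim, and shows that finitely many blow-ups place all infinite grand orbits with $\nu>0$ on $X$.

On this new model, only finitely many divisors have an exceptional image or an exceptional preimage. Hence only finitely many grand orbits meet $X$ without lying on it. Each of them is finite or has $\nu=0$. By Lemma 1.4, each contains only finitely many divisors of $X$, q.e.d.
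\medskip

We fix such a model $X$. Let $\D$ be the union of the grand orbits which lie on $X$, and let $F$ be the sum of the remaining prime divisors of $X$. Let $\U\subset\V$ be the complement of the rays through the elements of $\D$. Put $A_n=\Lambda^nA$. Thus $A_n(w)$ is the mean log discrepancy of the $n$-th preimages of $w$. Since $\U$ is invariant under images and preimages, Lemma 1.3 gives
$$\int_\U A_n\,d\nu=q^{-n}\int_\U A\,d\nu\leq Cq^{-n}.\eqno(8)$$

\bigskip
{\bf 2. Proof of Theorem 1: totally invariant valuations}
\medskip

Let $\omega$ be a rational $d$-form with divisor $K_X$. The Hurwitz formula reads
$$(A+K_X)(v)=(A+K_X)(f^n_*v)+v(\omega/f^{n*}\omega).$$
Averaging over preimages replaces the last term by the valuation of a norm. We obtain a Cartier $b$-divisor $B_n$ such that
$$A_n=A-B_n,\qquad K_X+B_n\sim_\Q\Lambda^nK_X.\eqno(9)$$
Write $K_X=P-Q$ with $P$ and $Q$ very ample. By (1) and (2),
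$$|B_n-(B_n)_X|\leq Cq^{-n}A.\eqno(10)$$
The coefficient of a prime divisor $E\subset X$ in $(B_n)_X$ is $1-A_n(E)<1$. For $E\in\D$ it is non-negative, because $A_n(E)=\delta^{-n}\sum r\leq1$.

\medskip
{\bf Lemma 2.1} {\it There are an integer $a_0>0$ and a function $b$ as in Lemma 1.1 such that $A_\infty=A+a_0F-b$ satisfies
$$\Lambda A_\infty=A_\infty,\qquad0\leq A_\infty\leq CA_n\ \mbox{ for all }n\geq0.$$}

{\it Proof:} By (9) and (3), $\gamma(B_n)$ is bounded. We have
$$\gamma(B_n)=\sum_{E\in\D}(1-A_n(E))\,\nu(E)+\int_\U(A-A_n)\,d\nu,$$
and the integral is non-negative by (8). So, by Lemma 1.4, the part of $(B_n)_X$ supported on $\D$ has bounded degree. The total degree of $(B_n)_X$ is bounded by (9) and (2). The remaining coefficients are less than $1$, so they are also bounded below.

Thus, for some $a_0$, the divisors $(B_n)_X+a_0F$ are effective and of bounded degree. By (10), $A_n\leq CA$ for all $n$. Apply Lemma 1.1 to the Ces\`aro means of these divisors. By (9) and (10), $A_\infty$ is a pointwise limit of Ces\`aro means of the $A_n$. Hence it is $\Lambda$-invariant, and $0\leq A_\infty\leq CA$. Applying $\Lambda^n$ gives the last inequality.
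\medskip

Let $\S=\{v\in\V: A_\infty(v)=0\}$ and $\S_1=\S\cap\{A=1\}$. As $\Lambda A_\infty=A_\infty$, all preimages of a point of $\S$ lie in $\S$.

On $\S$ we have $A\leq b\leq(v(I_2)+A)/2$. So there is a very ample effective divisor $D_0$ with
$$A\leq D_0\ \mbox{ on }\S.\eqno(11)$$
In particular only finitely many divisors of $X$ belong to $\S$. Also, by (1) and (2),
$$A_n\leq\Lambda^nD_0\leq Cq^{-n}A\ \mbox{ on }\S.\eqno(12)$$
Conversely, $v\in\S$ as soon as $\liminf A_n(v)=0$.

Define a metric on $\V\cup\{0\}$ by
$$\rho(v,v')=\sup\{|v(D)-v'(D)|:\ D\geq0\mbox{ on }X,\ \deg D\leq1\}.$$
Then $\rho(v,0)\leq A(v)$. By (11), $A(v)\leq C\rho(v,0)$ on $\S$.

\medskip
{\bf Lemma 2.2} {\it 1) Every $v\in\S$ is quasi-monomial.

2) If $A(v_j)=1$ and $A_\infty(v_j)\to0$, then a subsequence of $(v_j)$ converges for $\rho$ to a point of $\S_1$. In particular $\S_1$ is compact for $\rho$.}

\medskip
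{\it Proof:} 1) We use the following result. Let $v\in\V$ and let $I$ be a non-zero ideal. Suppose that $A(w)+w(I)\geq A(v)+v(I)$ for every valuation $w$ which is at least $v$ on all ideals. Then $v$ is quasi-monomial. Indeed, $v$ computes an asymptotic jumping number by \cite[Theorem 7.8]{JM}, and such valuations are quasi-monomial by \cite{Z}.

If $v\in\S$ and $w\geq v$, then
$$A(w)+a_0F(w)\geq b(w)\geq b(v)=A(v)+a_0F(v).$$
So the result applies with $I={\cal O}(-a_0F)$.

2) We may assume that $v_j\to v$ pointwise. On $\{A\leq1\}\cup\{0\}$ the function $b$ is a uniform limit of continuous functions. So $b(v)-a_0F(v)=1$. Since $A(v)\leq1$ and $A_\infty(v)\geq0$, we get $v\in\S_1$.

It remains to prove that $\rho(v_j,v)\to0$. If $\deg D\leq1$, then $v_j(D)$ and $v(D)$ are within $1/m$ of $v_j(J(mD))/m$ and $v(J(mD))/m$. The ideal $J(mD)$ is generated by sections of a line bundle which depends only on $m$. So it suffices to show that $v_j\to v$ uniformly on $V\setminus\{0\}$, for each finite-dimensional space $V\subset k(X)$.

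By 1), $v$ is monomial on a smooth model $W$ at the generic point $\xi$ of a smooth stratum $S$. We may assume that its weights on the local equations $y_1,\dots,y_s$ of the divisors $E_1,\dots,E_s$ through $S$ are linearly independent over $\Q$.

Choose a basis of $V$ adapted to the filtration by $v$. Every non-zero element of $V$ then has the form $y^\beta(u+u')$, with $\beta$ in a finite set. Here $u\neq0$ lies in a fixed finite-dimensional space whose non-zero elements have value $0$. The element $u'$ lies in the span of finitely many fixed elements of positive value. Thus $v_j(u')\geq c$ for large $j$, and we only have to show that $v_j(u)\to0$ uniformly in $u$.

After toric blow-ups, all the $u$ are units at $\xi$. Write ${\rm div}(u)=D_u-D_\infty$, where $D_\infty$ is fixed, $D_u$ moves in a fixed linear system, and neither contains $S$. For some $\epsilon>0$ all the pairs $(S,\epsilon D_u|_S)$ are log canonical. By inversion of adjunction, $(W,\sum E_i+\epsilon D_u)$ is log canonical near $S$. For large $j$ the centre of $v_j$ lies in $S$, and so
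$$\epsilon\,v_j(D_u)\leq A(v_j)-v_j(K_{W/X})-\sum v_j(E_i).$$
The right side tends to its value at $v$, which is $0$. Finally, $v_j(D_\infty)\to0$.

\medskip
{\bf Proposition 2.3} {\it The map $\varphi=q^{-1}f_*$ is a bijection of $\S$, and an isometry of $\S\cup\{0\}$ for a metric equivalent to $\rho$. Every point of $\S$ is totally invariant and recurrent.}

\medskip
{\it Proof:} For nef $M$, the description of $M_X-M$ as an infimum shows that this function is $\deg(M)$-Lipschitz for $\rho$.

Let $D\geq0$ have degree at most $1$, and write its class as a difference of nef classes of bounded degree. By (2), the function $f^{n*}D$ is $Cq^n$-Lipschitz. So the maps $\varphi^n$ are uniformly Lipschitz. Consequently
$$\rho'(v,v')=\sup_{n\geq0}\rho(\varphi^nv,\varphi^nv')$$
is equivalent to $\rho$, and $\varphi$ does not increase $\rho'$.

Let $w\in\S$. By (12), for every $n$ there is $w_n\in\S$ with $\varphi^nw_n=w$ and $A(w_n)\leq CA(w)$. Put $w_i=\varphi^{n-i}w_n$ for $0\leq i\leq n$. These points lie in $\S$ and stay at bounded distance from $0$. By Lemma 2.2, they lie in a compact subset of $\S\cup\{0\}$ which does not depend on $n$.

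Do the same for a second point $w'\in\S\cup\{0\}$. Given $\epsilon>0$, for large $n$ there are $i<j$ with $\rho'(w_i,w_j)<\epsilon$ and $\rho'(w'_i,w'_j)<\epsilon$. Applying $\varphi^j$, we find that $\varphi^{j-i}$ moves both $w$ and $w'$ by less than $\epsilon$. So $w$ is recurrent, and
$$\rho'(w,w')\leq\rho'(\varphi w,\varphi w')+2\epsilon.$$
Thus $\varphi$ preserves distances on $\S\cup\{0\}$. Applying $\varphi^{i+1}$ instead, we find that $\varphi w$ is within $\epsilon$ of $w_{j-i-1}$. Hence $\varphi w\in\S$.

All preimages of a point of $\S$ lie in $\S$, where $\varphi$ is injective. So there is exactly one, q.e.d.
\medskip

Since $\varphi$ preserves the distance to $0$, two proportional points of an orbit are equal. So if some point of $\S$ is not periodic for $\varphi$, we are in case (b).

\bigskip
{\bf 3. End of the proof of Theorem 1}
\medskip

We begin with an estimate which uses neither Lemma 2.2 nor Proposition 2.3.

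\medskip
{\bf Lemma 3.1} {\it There is a constant $C_1$ with the following property. Let $0<\tau<1$ be rational, and let $n$ be large enough in terms of $\tau$. Let $\Psi\sim_\Q\tau H+\Lambda^nK_X$ be a Cartier $b$-divisor such that $\Psi\geq0$ on $\D$ and $\Psi\geq-A_n$ everywhere. Then $|\Psi|\leq C_1\tau A$, and
$$|\Psi(v)-\Psi(v')|\leq C_1(\tau\rho(v,v')+q^{-n})\quad\mbox{when }A(v)=A(v')=1.$$}

{\it Proof:} Write $\tau H+\Lambda^nK_X$ as
$$\frac\tau2H+\Bigl(\Lambda^nP+\frac\tau2H-(\Lambda^nQ)_X\Bigr)+\Bigl((\Lambda^nQ)_X-\Lambda^nQ\Bigr).\eqno(13)$$
By (2), the middle term is semiample and big for large $n$. The last term is effective and exceptional over $X$. So there is an effective $\Psi_0\sim_\Q\Psi$. Its trace has degree at most $C\tau$, and (1) gives $\Psi_0\leq C\tau A$.

We have $\Psi_0-\Psi={\rm div}(g)/m$ for a rational function $g$ and an integer $m\geq1$. The positive and negative parts $N^\pm$ of this $b$-divisor are semiample and linearly equivalent. By hypothesis $N^+\leq\Psi_0$ on $\D$, and $N^+\leq\Psi_0+A_n$ on $\U$. Hence (8) gives
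$$\gamma(N^+)\leq\gamma(\Psi_0)+Cq^{-n}\leq C\tau.$$
By (3), $\deg N^\pm\leq C\tau$, and so $N^\pm\leq C\tau A$. This proves the first inequality.

It follows that $\Psi_X+C\tau F$ is effective, of degree $O(\tau)$. So $\Psi_X$ is $C\tau$-Lipschitz. As in (10), $|\Psi-\Psi_X|\leq Cq^{-n}A$, and the second inequality follows.
\medskip

From now on we assume that every point of $\S$ is periodic for $\varphi$, and we prove (a).

\medskip
{\bf Lemma 3.2} {\it The divisorial valuations are dense in $\S_1$ for $\rho$.}

\medskip
{\it Proof:} Let $v\in\S$. Replacing $f$ by an iterate does not change $\S$. So we may assume that $q$ is an integer and $f_*v=qv$.

Write $v$ as a monomial valuation in $y_1,\dots,y_s$ at a point $\xi$, with independent weights. Its residue field is $\kappa=k(\xi)$. Since $v$ is totally invariant, its local degree $q^s[\kappa:f^*\kappa]$ equals $\delta$.

We have $f^*y_i=u_iy_i^q$ with $v(u_i)=0$. On a suitable toric blow-up, the local ring at the centre $\xi'$ of $v$ contains $f^*{\cal O}_\xi$, and the $u_i$ are units in it.

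Let $v'$ be monomial in the $y_i$ with weights close to those of $v$. It is again centred at $\xi'$. An element of ${\cal O}_\xi$ is a finite sum of distinct monomials $y^\beta$ with unit coefficients. Its pull-back is a sum of the monomials $y^{q\beta}$ with unit coefficients. Hence $f_*v'=qv'$.

The graded field of $v'$ is that of $\kappa[y^{\pm1}]$, so the local degree at $v'$ is again $q^s[\kappa:f^*\kappa]=\delta$. Thus $v'$ is the only preimage of $qv'$, and $A_n(v')=q^{-n}A(v')$. Therefore $v'\in\S$. Take rational weights tending to those of $v$, normalize, and apply Lemma 2.2.

\medskip
{\bf Proposition 3.3} {\it There are a $\Q$-factorial projective model $Y$ and an integer $N\geq1$ such that the set of prime divisors of $Y$ is stable under images and preimages by $f^N$.}

\medskip
{\it Proof:} We make a series of choices, in this order.

First, each $v\in\S_1$ is positive on the ideal of its own centre. By compactness, some product $I$ of powers of these ideals satisfies $v(I)\geq A(v)$ on $\S$. Any divisor of $X$ on which $I$ vanishes belongs to $\S$. Let $Z$ be the Cartier $b$-divisor $v\mapsto v(I)$. Choose a rational $\epsilon>0$ such that $H/2-\epsilon Z$ is semiample.

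Next, by Lemmas 2.2 and 3.2, there are a finite set $\G\subset\S$ of prime divisors and a number $a>0$ with the following property:

\medskip
$(*)$ every $v$ with $A(v)=1$ and $A_\infty(v)\leq a$ is within $\epsilon/(2C_1)$ of $\ord_G/A(G)$ for some $G\in\G$.
\medskip

We enlarge $\G$ so that it is a union of cycles of $f$ and contains all divisors of $X$ which belong to $\S$. If $\S$ is empty, then $\G$ is empty and $(*)$ says that $A_\infty>aA$.

By Lemma 2.1, we can choose a rational $0<\tau<1$ so small that, for all $n$,
$$A_\infty(v)>aA(v)\ \mbox{ implies }\ A_n(v)\geq2C_1\tau A(v).\eqno(14)$$
We also require $\tau\epsilon A(G)<1$ for $G\in\G$. Then we take $n$ large in terms of all these data.

Finally, let $W\to X$ be a smooth model carrying $B_n$, $\Lambda^nK_X$, $Z$ and all the $G\in\G$. We require that the support of $B_n$, the $G\in\G$ and the divisors of $W$ outside $\D$ together have simple normal crossings. Let ${\cal E}$ be the finite set of prime divisors of $W$ outside $\D\cup\G$. Choose a rational $0<\eta<1$ smaller than $A_n(E)/2$ for all $E\in{\cal E}$.

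Let $H'$ be the pull-back of a general member of $|H|$, and put
$$\Delta=\sum_{E\in\D\setminus\G}(1-A_n(E))E+\sum_{G\in\G}(1-\tau\epsilon A(G))G+\sum_{E\in{\cal E}}(1-\eta)E+\tau H'.$$
The pair $(W,\Delta)$ is klt. By (9), $K_W+\sum_E(1-A_n(E))E\sim_\Q\Lambda^nK_X$, where the sum is over all prime divisors of $W$. Therefore $K_W+\Delta\sim_\Q\tau H+\Lambda^nK_X+\Gamma$, where
$$\Gamma=\sum_{G\in\G}(A_n(G)-\tau\epsilon A(G))G+\sum_{E\in{\cal E}}(A_n(E)-\eta)E.$$
The effective $\Q$-divisors equivalent to $K_W+\Delta$ are thus the effective sums $\Psi+\Gamma$ with $\Psi\sim_\Q\tau H+\Lambda^nK_X$. We now find their fixed part.

In (13), write $\frac\tau2H$ as the sum of $\tau\epsilon Z$ and a semiample divisor. The divisor $\tau\epsilon Z+\Gamma$ is effective, and it has no component in $\D\setminus\G$. Hence $K_W+\Delta$ is big. Moreover, each $E\in\D\setminus\G$ is missing from some effective $\Psi+\Gamma$.

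Now let $\Psi+\Gamma$ be any effective member. By (12), for $G\in\G$,
$$\Psi(G)\geq(\tau\epsilon-Cq^{-n})A(G)>0.\eqno(15)$$
So $\Psi\geq0$ on $\D$. A reduced simple normal crossing divisor on $W$ is log canonical, which gives $\Gamma\leq A_n$ on $\V$. Thus $\Psi\geq-A_n$, and Lemma 3.1 applies to $\Psi$.

Let $E\in{\cal E}$. If $A_\infty(E)>aA(E)$, then Lemma 3.1 and (14) give $\Psi(E)\geq-A_n(E)/2$. If $A_\infty(E)\leq aA(E)$, then Lemma 3.1, $(*)$ and (15) give
$$\Psi(E)/A(E)\geq\tau\epsilon/2-Cq^{-n}>0.$$
In both cases, the coefficient of $E$ in $\Psi+\Gamma$ is at least $A_n(E)/2-\eta$. This number is positive and does not depend on $\Psi$.

By \cite[Theorem 1.2]{BCHM}, a projective klt pair with big log canonical divisor has a $\Q$-factorial projective log terminal model. The map to that model extracts no divisor, and it contracts exactly the divisors in the asymptotic fixed part. Let $Y$ be such a model of $(W,\Delta)$. Its prime divisors are those of $\D\setminus\G$, together with some members of $\G$. By Proposition 2.3, it suffices to choose $N$ so that $f^N$ fixes each member of $\G$, q.e.d.

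\medskip
{\it Proof of Theorem 1:} We may take $N$ divisible by $d$, so that $q^N$ is an integer. Put $g=f^N$. By Proposition 3.3, pull-back and push-forward of divisors on $Y$ commute with iteration of $g$, and $g_*g^*=\delta^N$. By (2), the operator $u=q^{-N}g^*$ on $N^1(Y)_{\bf R}$ has bounded positive and negative powers. So the closure of the group it generates is compact.

Let $L$ be ample on $Y$. For some $m\geq1$, the class $u^mL$ is so close to $L$ that it is ample. Let $Y'\to Y$ be the normalization of $Y$ in the field extension defined by $g^m$. The birational models $Y'$ and $Y$ have the same prime divisors. The pull-back of $L$ is ample on $Y'$, and its transform $g^{m*}L$ is ample on $Y$. Hence $Y'=Y$, and $h=g^m$ is a finite endomorphism of $Y$.

Average $L$ over the closure of the group generated by $u^m$. The result is an ample eigenvector of $h^*$ with the integer eigenvalue $q^{Nm}$. So there is also an integral ample eigenvector. By \cite[Lemma 2.3]{NZ}, numerical equivalence can be improved here to linear equivalence. Thus $h$ is polarized.

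Finally, let $Y''$ be the normalization of the closure of the image of
$$y\mapsto(y,f(y),\dots,f^{Nm-1}(y))\in Y^{Nm}.$$
On $Y''$ the map $f$ is induced by the morphism
$$(y_0,\dots,y_{Nm-1})\mapsto(y_1,\dots,y_{Nm-1},h(y_0)).$$
Its $Nm$-th iterate is induced by $h\times\dots\times h$, which is polarized. This proves (a).

\bigskip
{\bf 4. Proof of Theorem 2}
\medskip

1) Since $X$ is not uniruled, $K_X$ is pseudo-effective \cite{BDPP}. Choose a rational $0<\tau<1$ with $C_1\tau\leq1/2$, and an effective divisor $\Sigma\sim_\Q K_X+\tau H$. By (9), $\Psi=\Sigma+B_n$ is equivalent to $\tau H+\Lambda^nK_X$. It is non-negative on $\D$, and $\Psi\geq A-A_n$. So Lemma 3.1 gives
$$A_n\geq A/2\quad\mbox{for all large }n.\eqno(16)$$
Hence $A_\infty\geq A/2$, and $\S$ is empty. The proof of Proposition 3.3 now works with $\G=\emptyset$ and $a=1/4$, without Lemma 2.2, and we obtain (a).

A non-uniruled normal projective variety with a polarized endomorphism is a quotient of an abelian variety by a finite group acting freely in codimension one (\cite{NZ} and \cite[Theorem 1.21]{GKP}). Its canonical class is then torsion, so the endomorphism $f$ is \'etale in codimension one. By \cite[Lemma 2.12]{NZ}, $f$ lifts to the minimal such abelian cover.

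\medskip
2) We may assume that the fibration is a morphism $\pi:X\to B$, with $B$ smooth and not uniruled. The map $f$ sends general fibres to fibres, and so induces a self-map $g$ of $B$.

The degrees of the iterates of $g$ are $O(q^n)$, so its topological degree is at most $q^{d-1}$. Intersecting $f^{n*}H$ with a general fibre shows that the degree of $f$ on fibres is at most $q$. The product of these two degrees is $q^d$, so both bounds are attained. Thus $g$ has minimal growth, and (16) holds for $g$ on a suitable model of $B$. (If $B$ is a curve, $g$ is \'etale and this is clear.)

Let $v\in\S$, and suppose that its restriction $w$ to $k(B)$ is non-trivial. Let $v_n$ be the unique $n$-th preimage of $v$. The generic fibre of $\pi$ is geometrically integral, so $f^{n*}k(X)$ and $k(B)$ are linearly disjoint over $g^{n*}k(B)$. Hence every $n$-th preimage of $w$ is the restriction of an $n$-th preimage of $v$. So $w$ has just one, namely $w_n=v_n|_{k(B)}$.

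Let $J$ be the ideal of maximal minors of $d\pi$. Comparing volume forms and using (12), we get
$$A_B(w_n)\leq A(v_n)+v_n(J)\leq CA(v_n)\leq Cq^{-n}A(v).$$
This contradicts (16) for $g$.

So every $v\in\S$ is trivial on $k(B)$. It is therefore proportional to the valuation of a horizontal prime divisor of $X$. By (11), there are only finitely many such divisors. Proposition 2.3 shows that all points of $\S$ are periodic, and Section 3 gives (a).

\medskip
{\bf Remark:} Boundedness of $q^{-n}(f^{n*}H\cdot H^{d-1})$ was needed to produce a big invariant class $\theta$. If one only assumes that the first dynamical degree is $q$, this sequence may be unbounded, as it is for $(x^2,\,xy^2)$. It is natural to expect an invariant fibration in that case, but the arguments above do not give one.

\end{document}
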